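\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\hs}{\hat s}
\newcommand{\rsub}{\rho_{\mathrm{sub}}}
\newcommand{\rxos}{\rho_{\mathrm{xos}}}
\newcommand{\rprof}{\rho_{\mathrm{profit}}}

\title{Optimal Approximation Ratios for Budget-Feasible Contracts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Feldman, Gal-Tzur, Ponitka and Schlesinger showed that budget-feasible multi-agent contracts can be approximated within a constant factor for every BEST objective, using value queries for submodular rewards and demand queries for XOS rewards. We determine the optimal constants in both models and for every budget.

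For submodular rewards, the optimal ratio for profit, reward and welfare is $1/(1-\omega)\approx2.310$, where $\omega e^\omega=1$. For XOS rewards, it is $2+\sqrt3$ for reward and welfare. For profit it is an explicit function of the budget, equal to about $2.228$ when there is no budget constraint. The best previous ratios for unbudgeted profit were $6.128$ and $188$, respectively. We also find the optimal ratio for the class of all BEST objectives, which is at most $6.484$ for submodular rewards and at most $6.763$ for XOS rewards. Our algorithms are deterministic and come arbitrarily close to these ratios. The matching lower bounds are unconditional and hold for randomized algorithms.
\end{abstract}

\section{Introduction}

A principal who hires a team often sees only whether the project succeeds, and not who worked on it. She must then pay for success. In the model of D\"utting, Ezra, Feldman and Kesselheim \cite{DEFK23}, which builds on \cite{BFN06}, a set function $f$ gives the success probability of each team. The payment $p(S)$ that makes a team $S$ work depends on the marginal contribution of each member. Adding an agent can therefore raise the price of everyone else, and this distinguishes contract design from optimization under a knapsack constraint.

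\medskip\noindent\textbf{Budget Constraints.}
Feldman, Gal-Tzur, Ponitka and Schlesinger \cite{FGPS25} added the constraint $p(S)\le B$. They also introduced the class of BEST objectives, which contains profit, reward and welfare. Their main theorem is a constant-factor approximation for every BEST objective and every budget. It uses value queries when $f$ is submodular and demand queries when $f$ is XOS.

The constants have since been improved, but they remain far from the known lower bounds. Even for unbudgeted profit with submodular $f$, the best algorithm has ratio $6.128$ \cite{FSS26}, while the hardness result of \cite{EFS24} is about $1.43$. This leaves two questions.

\smallskip\noindent\textbf{Question 1:} \emph{What is the best achievable ratio for profit, reward and welfare?}

\smallskip\noindent\textbf{Question 2:} \emph{What is the best constant in the theorem of \cite{FGPS25} for all BEST objectives?}

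\smallskip\noindent We answer both, for every budget $B\in(0,1]$.

\subsection{Our Results}

Table~\ref{tab} lists the results for $B=1$, which for profit is the unbudgeted problem. We call an objective \emph{standard} if it is a convex combination of profit, reward and welfare.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|c|c|}
\hline
\textbf{Rewards and oracle}&\textbf{Objective}&\textbf{Prior work}&\textbf{Optimal ratio (new)}\\\hline
Submodular, value&Profit&$6.128$ \cite{FSS26}&$1/(1-\omega)\approx2.310$\\
&Welfare&$222^*$&$1/(1-\omega)\approx2.310$\\
&All BEST&$222^*$&$\approx6.483$\\\hline
XOS, demand&Profit&$188$ \cite{AHT25}&$\approx2.228$\\
&Welfare&$188$ \cite{AHT25}&$2+\sqrt3\approx3.732$\\
&All BEST&$150401^*$&$\approx6.763$\\\hline
\end{tabular}
\caption{Approximation ratios for $B=1$. The optimal ratio for reward equals that for welfare. Starred entries apply the reductions of \cite{FGPS25} to the best earlier ratio for profit.}
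\label{tab}
\end{table}

\paragraph{Submodular Rewards.}
Let $\omega=0.56714\ldots$ solve $\omega e^\omega=1$, and define
\[
\rsub(B)=\Big(\max_{0\le y\le\omega}\,(1-Bye^y)(1-e^{-y})\Big)^{-1}.
\]
This function increases from $1/(1-\omega)$ as $B\to0$ to about $6.483$ at $B=1$.

\begin{maintheorem}[Approximation for Submodular Rewards]\label{thm:sub}
Let $f$ be submodular, $B\in(0,1]$ and $\eps>0$. A deterministic polynomial-time algorithm with value queries finds a $(\rho+\eps)$-approximate budget-feasible team, where
\begin{enumerate}[label=(\roman*),nosep]
\item $\rho=1/(1-\omega)$ for every standard objective;
\item $\rho=\rsub(B)$ for every BEST objective.
\end{enumerate}
\end{maintheorem}

\paragraph{XOS Rewards.}
Let $\beta^*=0.71533\ldots$ be the root in $(0,1)$ of $\beta=2(1-\beta)\ln\frac1{1-\beta}$. Given $B$, put $\beta=\min(B,\beta^*)$ and $\lambda^2=2\beta^{-2}\ln\frac1{1-\beta}$. Let $F_B(b)$ be the solution of $F=1+\lambda\sqrt{bF}$, and define
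\[
\rprof(B)=\max_{0\le b\le B}(1-b)F_B(b),\qquad \rxos(B)=F_B(B).
\]
Both tend to $2+\sqrt3$ as $B\to0$. At $B=1$ they are $2.2277\ldots$ and $6.7629\ldots$.

\begin{maintheorem}[Approximation for XOS Rewards]\label{thm:xos}
Let $f$ be XOS, $B\in(0,1]$ and $\eps>0$. A deterministic polynomial-time algorithm with value and demand queries finds a $(\rho+\eps)$-approximate budget-feasible team, where
\begin{enumerate}[label=(\roman*),nosep]
\item $\rho=2+\sqrt3$ for every standard objective;
\item $\rho=\rprof(B)$ for profit;
\item $\rho=\rxos(B)$ for every BEST objective.
\end{enumerate}
\end{maintheorem}

\paragraph{Matching Lower Bounds.}
These ratios are optimal.

\begin{maintheorem}[Optimality]\label{thm:lb}
Fix $B\in(0,1]$ and $\eps>0$. In each of the following cases, no randomized algorithm making $2^{o(\sqrt n)}$ queries has expected approximation ratio $\rho-\eps$.
\begin{enumerate}[label=(\roman*),nosep]
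\item Submodular $f$ with value queries: $\rho=1/(1-\omega)$ for each of profit, reward and welfare, and $\rho=\rsub(B)$ for some BEST objective.
\item XOS $f$ with value and demand queries: $\rho=2+\sqrt3$ for reward and for welfare, $\rho=\rprof(B)$ for profit, and $\rho=\rxos(B)$ for some BEST objective.
\end{enumerate}
\end{maintheorem}

We do not determine the optimal ratio for submodular $f$ with demand queries, which is a third model. Our algorithms do improve the best ratio known there for unbudgeted profit, from $3.287$ \cite{FSS26} to $2.228$.

\subsection{Key Techniques and Insights}

\paragraph{Where the Constants Come From.}
Following \cite{DEFK23}, we give an agent of cost $c_i$ the size $\sqrt{c_i}$. An optimal team with reward $1$ and payment $1$ has total size at most $1$. If all agents are small and $f$ is submodular, a greedy team of size $y$ has reward $1-e^{-y}$. Deleting weak members along the way keeps all marginals at least $e^{-y}$ per unit of size. The payment is then at most $ye^y$, so the budget runs out at $y=\omega$. For XOS rewards we use a quadratic potential that increases whenever we delete the weakest member of a team that is too expensive.

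\paragraph{Large Agents.}
Most of the work goes into showing that large agents do not worsen these ratios. We guess the large members of an optimal team, as is usual for knapsack constraints \cite{Svi04}. Here guessing is not enough, because agents chosen later may destroy their marginals. In the submodular case we set a threshold for each large agent. An agent above its threshold contributes enough to replace the small agents it displaces, and the agents below their thresholds can all be dropped at an affordable loss.

\subsection{Organization}
Section~\ref{sec:model} defines the model and Section~\ref{sec:struct} gives the common tools. Sections~\ref{sec:sub}, \ref{sec:xos} and~\ref{sec:lb} prove Theorems~\ref{thm:sub}, \ref{thm:xos} and~\ref{thm:lb}.

\subsection{Related Work}

\paragraph{Combinatorial Contracts.}
The first constant-factor algorithms are due to \cite{DEFK23}. We take from that paper the square-root prices, their analysis by Cauchy--Schwarz, and the idea of shrinking a demand set one agent at a time. Feldman, Schlesinger and Shani \cite{FSS26} refined the method for submodular rewards by also guessing the optimal payment. Approximation schemes for submodular rewards were ruled out by \cite{EFS24} for value queries and by \cite{DEFK25} for demand queries. For subadditive rewards the ratio is $\Theta(\sqrt n)$ \cite{DEFK23,EFMS26}.

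\paragraph{Contracts with Budget Constraints.}
The closest work is \cite{FGPS25}. Its reductions turn a ratio $\gamma$ for unbudgeted profit into a ratio $36\gamma+1$ (submodular) or $800\gamma+1$ (XOS) for any BEST objective. Aharoni, Hoefer and Talgam-Cohen \cite{AHT25} gave direct algorithms for welfare and reward, and an $e/(e-1)$ hardness result for submodular welfare. With combinatorial actions, budgets rule out any finite ratio \cite{FGPS26}.

\paragraph{Query Lower Bounds.}
Our hard instances hide a good team inside a symmetric function. This method goes back to Nemhauser and Wolsey \cite{NW78} for value queries. Badanidiyuru, Dobzinski and Oren \cite{BDO12} used it for demand queries to XOS functions. What is new in our instances is the choice of symmetric function, which also forces the payments to be high.

\section{Model and Preliminaries}\label{sec:model}

\paragraph{The Model.}
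There is a set $A$ of $n$ agents with costs $c_i\ge0$, and a monotone function $f:2^A\to[0,1]$ with $f(\emptyset)=0$. We write $f_S(i)=f(S)-f(S-i)$ for $i\in S$, and $f(X\mid Y)=f(X\cup Y)-f(Y)$. For a vector $a$ we write $a(X)=\sum_{i\in X}a_i$. The least payment under which the team $S$ works in equilibrium is \cite{DEFK23}
\[
p(S)=\sum_{i\in S}\frac{c_i}{f_S(i)},
\]
where $0/0=0$. We call $\alpha_i=c_i/f_S(i)$ the \emph{share} of $i$ in $S$, and $s_i=\sqrt{c_i}$ the \emph{size} of $i$. A team is \emph{budget-feasible} if $p(S)\le B$.

\paragraph{Reward Functions and Oracles.}
The function $f$ is \emph{submodular} if $f_S(i)$ is nonincreasing in $S$. It is \emph{XOS} if it is a maximum of nonnegative additive functions. Every monotone submodular function is XOS. A value query returns $f(S)$. A demand query with prices $q\ge0$ returns a maximizer of $f(S)-q(S)$, with ties broken in a fixed order.

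\paragraph{Objectives.}
The \emph{reward} of $S$ is $f(S)$, its \emph{profit} is $g(S)=(1-p(S))f(S)$, and its \emph{welfare} is $f(S)-c(S)$. For $\kappa\in[0,1]$ we put $w_\kappa(S)=f(S)-\kappa c(S)$. Note that $g(\{i\})=f(\{i\})-c_i$ whenever $p(\{i\})$ is finite.

\begin{definition}[BEST Objectives \cite{FGPS25}]
An objective $\varphi$, computable in polynomial time with value queries, is BEST if $g(S)\le\varphi(S)\le f(S)$ and $\varphi(S)\le f(S-i)+\varphi(\{i\})$ for all $S$ and $i\in S$.
\end{definition}

\paragraph{Conventions.}
Each algorithm builds a list of teams and returns the best budget-feasible team on it. The list always contains all singletons, the empty team, and the team of all zero-cost agents. We assume that $\eps$ is below a small absolute constant, and in Sections~\ref{sec:sub} and~\ref{sec:xos} the notation $O(\cdot)$ hides only absolute constants. It suffices to prove ratios of the form $(1+O(\eps))\rho$. We assume that the optimal value is positive.

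The input numbers and oracle answers have at most $L$ bits, and we treat arithmetic, including square roots, as exact. Real parameters are taken from the grid $\Gamma$ of powers of $1+\eps$ between $2^{-\mathrm{poly}(n,L)}$ and $2^{\mathrm{poly}(n,L)}$. Every parameter we need lies in this range. Both algorithms run in time $n^{O(1/\eps)}\mathrm{poly}(L)$. Rescaling $f$ or $c$ only rescales the grids, so we normalize freely in the analysis.

\section{Structural Insights}\label{sec:struct}

\subsection{Shares and Sizes}

\begin{lemma}[Basic Bounds]\label{lem:basic}
Let $f$ be XOS and $X\subseteq S$. Then
\begin{enumerate}[label=(\roman*),nosep]
\item $\sum_{i\in X}f_S(i)\le f(X)$.
\end{enumerate}
If moreover $p(S)\le1$ and $\alpha_i$ are the shares in $S$, then
\begin{enumerate}[label=(\roman*),nosep,start=2]
\item $s(X)^2\le\alpha(X)\sum_{i\in X}f_S(i)\le\alpha(X)f(X)$;
\item $p(\{i\})\le\alpha_i$ for $i\in S$, and $p(X)\le\alpha(X)$ if $f$ is submodular;
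\item at most one agent has $\alpha_i>1/2$, and the agents with $\alpha_i\le1/2$ have total size at most $\sqrt{2w_\kappa(S)}$, for every $\kappa\in[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) are essentially from \cite{DEFK23}. Take an additive $a\le f$ with $a(S)=f(S)$. Then $f_S(i)\le a_i$, which gives (i). Part (ii) is Cauchy--Schwarz applied to $s_i=\sqrt{\alpha_if_S(i)}$. Part (iii) follows from $f_S(i)\le f(\{i\})$ and from the definition of submodularity. For (iv), the numbers $f_S(i)-\kappa c_i$ are nonnegative and sum to at most $w_\kappa(S)$. Each is at least $f_S(i)/2$ when $\alpha_i\le1/2$, so the bound follows from (ii).
\end{proof}

\subsection{Peeling}

Let $X$ and $H$ be disjoint. The \emph{peeling sequence} of $X$ over $H$ starts at $X$ and repeatedly deletes an agent of positive size that minimizes $f_{X\cup H}(i)/s_i$, where $X$ is the current set. We take $H=\emptyset$ unless stated otherwise.

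\begin{lemma}[Peeling Preserves Density]\label{lem:peel}
If $f$ is submodular, then $f(X\mid H)/s(X)$ does not decrease along the peeling sequence. This holds for any positive sizes.
\end{lemma}

\begin{proof}
We have $\sum_{i\in X}f_{X\cup H}(i)\le f(X\mid H)$. So the deleted agent has marginal per unit size at most $f(X\mid H)/s(X)$.
\end{proof}

In the next lemma, $\pi(F)$ is the payment we are willing to make for reward $F$.

\begin{lemma}[A Potential for Peeling]\label{lem:pot}
Let $\pi\ge0$ be nondecreasing, let $\Lambda(F)=\int_0^F\pi$, and let
\[
\Psi(X)=\Lambda(f(X))-\tfrac12\big(s(X)^2+c(X)\big).
\]
The peeling sequence of any $X$ contains a team $Y$ with $p(Y)\le\pi(f(Y))$ and $\Psi(Y)\ge\Psi(X)$.
\end{lemma}

\begin{proof}
Suppose that $p(X)>\pi(f(X))$, and let $i$ be the next agent deleted. By the choice of $i$, we have $p(X)\le s(X)s_i/f_X(i)$. Hence $\pi(f(X))f_X(i)<s_is(X)$. Deleting $i$ lowers $\Lambda(f(X))$ by at most $\pi(f(X))f_X(i)$, and lowers $\frac12(s(X)^2+c(X))$ by exactly $s_is(X)$. So $\Psi$ increases until the payment condition holds. The last team of the sequence has payment $0$.
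\end{proof}

\subsection{Standard Objectives}

\begin{lemma}[Reduction to $w_\kappa$]\label{lem:std}
Let $\varphi$ be standard, and let $S^\star$ satisfy $b=p(S^\star)\le1$ and $\varphi(S^\star)>0$. There is a $\kappa\in[0,1]$ such that every $T$ with $p(T)\le b$ satisfies $\varphi(T)/\varphi(S^\star)\ge w_\kappa(T)/w_\kappa(S^\star)$.
\end{lemma}

\begin{proof}
Write $\varphi=(1-\theta_1p)f-\theta_2c$, where $\theta_1,\theta_2\ge0$ and $\theta_1+\theta_2\le1$. Put $\kappa=\theta_2/(1-\theta_1b)$. Then $\varphi(T)\ge(1-\theta_1b)w_\kappa(T)$, with equality for $T=S^\star$.
\end{proof}

If $b=0$, the team of zero-cost agents is optimal. Otherwise we divide the costs by $b$ and multiply $\kappa$ by $b$. So for standard objectives we may assume that $p(S^\star)=1$, and look for a team $T$ with $p(T)\le1$ and large $w_\kappa(T)$.

\section{Submodular Rewards}\label{sec:sub}

\paragraph{Algorithm 1.}
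For all $z,\mu\in\Gamma$ and all $H\subseteq A$ with $|H|\le2/\eps$, do the following.
\begin{enumerate}[nosep]
\item Let $N=\{i\notin H:s_i\le z\}$ and $\hs_i=s_i+z/n$. Set $G=\emptyset$ and record it.
\item Run $\lceil n/\eps^3\rceil$ rounds, stopping early if $G=N$. In each round, add to $G$ an agent $i\in N\setminus G$ maximizing $f(\{i\}\mid G\cup H)/\hs_i$. Then, while some $j\in G$ has $f_{G\cup H}(j)<\mu\hs_j$, delete $j$. Record $G$.
\item For each recorded $G$ and each $H'\subseteq H$, list $X\cup H'$ for every $X$ in the peeling sequence of $G$ over $H'$, using the sizes $\hs$.
\end{enumerate}
In particular, every team of at most $2/\eps$ agents is listed. Every recorded $G$ satisfies
\begin{equation}\label{eq:stable}
f_{G\cup H}(j)\ge\mu\hs_j\qquad\text{for all }j\in G.
\end{equation}

\subsection{Small Agents}

\begin{lemma}[Greedy with Deletions]\label{lem:greedy}
Fix $H$ and $z\in\Gamma\cap[\eps,2\eps]$. Let $O\subseteq N$ and $R=f(O\mid H)$. Suppose that $P,R,x\in[1/20,3]$ and $xe^xs(O)^2\le PR$. Then for some $\mu\in\Gamma$ with $\mu=\Theta(1)$, some recorded $G$ satisfies
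\[
\hs(G)\le P\mu+O(\eps)\qquad\text{and}\qquad f(G\mid H)\ge(1-e^{-x})R-O(\eps).
\]
\end{lemma}

\begin{proof}
Write $h=f(\cdot\mid H)$. Put $u=e^{-x}$, $\sigma=\sqrt{PRu/x}$ and $\sigma'=\sigma+z$, so that $\hs(O)\le\sigma'$. Choose $\mu\in[uR/\sigma,(1+\eps)uR/\sigma]$. Then $x\sigma\le P\mu$ and $\mu\sigma'\ge uR$. Our target value is
\[
V=R-(1+\eps)\mu\sigma'=(1-u)R-O(\eps).
\]
If a round starts with $h(G)<V$, then by submodularity the agent $i$ that it adds has
\begin{equation}\label{eq:gain}
h(G+i)-h(G)\ \ge\ \frac{R-h(G)}{\sigma'}\,\hs_i\ >\ (1+\eps)\mu\hs_i.
\end{equation}
The quantity $h(G)-\mu\hs(G)$ starts at $0$. It grows by at least $\eps\mu z/n$ in such a round, since deletions only increase it. So $h(G)\ge V$ holds at the end of one of the first $O(n/\eps^2)$ rounds. Let $G$ be the first recorded set with this property.

To bound its size, define the concave function $C$ by $C(0)=0$ and $C'=\max\{\mu,(R-C)/\sigma'\}$. We claim that $h(G)\ge C(\hs(G))$ throughout these rounds. A deletion of $j$ preserves this, because it lowers $h$ by less than $\mu\hs_j$ and lowers $C$ by at least $\mu\hs_j$. For an addition, let $s$ be the current size. Since $C(s)\le h(G)<V$, we have $C'(s)=(R-C(s))/\sigma'$. Using \eqref{eq:gain} and $\hs_i\le2z\le\sigma'$, we get
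\[
h(G+i)\ge C(s)+C'(s)\hs_i\ge C(s+\hs_i),
\]
which proves the claim.

As long as $C(s)<R-\mu\sigma'$, we have $C(s)=R(1-e^{-s/\sigma'})$. So at the start of the last round $Re^{-s/\sigma'}>\mu\sigma'\ge uR$, that is, $s<x\sigma'\le P\mu+O(\eps)$. That round adds size at most $2z$.
\end{proof}

\subsection{Large Agents}

Throughout this subsection we fix $y\in[1/4,\omega]$ and put
\[
P=ye^y,\qquad\tau=1-e^{-y},\qquad r=\tau/P.
\]
We aim for payment $P$ and value $\tau$. We will use the elementary bounds
\begin{equation}\label{eq:elem}
1-e^{-x}\le\frac{2x}{2+x}\le\frac{x}{\sqrt{1+x}}\qquad(x>0).
\end{equation}
The first gives $1-r-\tau=e^{-y}(1-\tau/y)\ge1/18$.

If the large agents and the discarded agents had total share $\bar\alpha$, then the small agents can be run with a correspondingly larger budget. The next inequality says that this gain covers all of our losses.

\begin{lemma}[The Gain Covers the Loss]\label{lem:num}
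Let $\alpha_0,\alpha_H\ge0$ with $\bar\alpha=\alpha_0+\alpha_H\le1$. Let $d\le r\alpha_0$ and $r\alpha_H\le m\le\tau$. Let $x$ be the largest number in $[y,\ln10]$ with $(1-\bar\alpha)xe^x\le P$, and let $u=e^{-x}$. Then
\[
m+(1-u)(1-d-m)-\sqrt{r\alpha_Hm}\ \ge\ \tau.
\]
\end{lemma}

\begin{proof}
Write $r\alpha_H=\zeta^2m$ with $\zeta\in[0,1]$. The left side is at least
\[
(1-u)(1-r\bar\alpha)+m(1-\zeta)\big(u-(1-u)\zeta\big).
\]
Put $E=0$ if $u\ge1/2$, and $E=\frac{(1-2u)^2}{4(1-u)^2}$ otherwise. Minimizing over $\zeta$ and using $m\le\tau$ shows that the second term is at least $-\tau(1-u)E$. Define
\[
\psi(x)=\frac1{1-e^{-x}}-\frac{e^{-x}}x,
\]
so that $(1-r\bar\alpha)/\tau=\psi(y)+(1-\bar\alpha)/P$. After dividing by $\tau(1-u)$, it suffices to prove
\begin{equation}\label{eq:psi}
\psi(y)+\frac{1-\bar\alpha}P\ \ge\ \frac1{1-u}+E.
\end{equation}
We have $\psi'(x)=e^{-x}\big((1+x)/x^2-(1-e^{-x})^{-2}\big)\le0$ by \eqref{eq:elem}. Hence $\psi(y)\ge\psi(\omega)>1.31$. For $u<1/2$, the right side of \eqref{eq:psi} equals $1+\frac1{4(1-u)^2}$. If $x=\ln10$, this is below $1.309$ and we are done.

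Otherwise $(1-\bar\alpha)/P=u/x$, and \eqref{eq:psi} reads $\psi(y)\ge\psi(x)+E$. There are three cases.
\begin{itemize}[nosep]
\item If $u\ge1/2$, this holds because $x\ge y$.
\item If $0.4\le u<1/2$, then $\psi(x)+E\le\psi(\ln2)+1/36<1.307$.
\item If $u<0.4$, then $\frac1{4(1-u)^2}=\frac14+\frac u2+\frac{u^2(3-2u)}{4(1-u)^2}\le\frac14+\frac u2+1.53u^2$. Also $u/x\ge eu^2$, since $ux\le1/e$. Therefore $\psi(x)+E\le1.25+u/2-1.18u^2<1.304$.\qedhere
\end{itemize}
\end{proof}

Fix $\kappa\in[0,1]$ and write $w=w_\kappa$. Fix a team $S^\star$ with $p(S^\star)\le1$, and let $\alpha_i$ be its shares.

\begin{definition}[Trimmed Teams]
A team $S\subseteq S^\star$ is \emph{trimmed} if
\begin{enumerate}[label=(T\arabic*),nosep]
\item $1-r\alpha(S^\star\setminus S)\le w(S)\le1$;
\item $w(S)-w(S-i)\ge r\alpha_i$ for every $i\in S$.
\end{enumerate}
\end{definition}

Every $S_0\subseteq S^\star$ satisfying (T1) contains a trimmed team. Indeed, all marginals of $w$ inside $S^\star$ are nonnegative, so deleting an agent that violates (T2) preserves (T1).

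\begin{lemma}[Key Lemma for Submodular Rewards]\label{lem:keysub}
Let $S$ be trimmed, $z\in\Gamma\cap[\eps,2\eps]$ and $H=\{i\in S:s_i>z\}$. Then $|H|\le2/\eps$. If $w(H)\le\tau$, then Algorithm~1 lists a team $T$ with $p(T)\le P$ and $w(T)\ge\tau-O(\eps)$.
\end{lemma}

\begin{proof}
Let $O=S\setminus H$. Lemma~\ref{lem:basic}(iv), applied to $S$, gives $|H|\le2/\eps$ and $c(O)\le z\,s(O)=O(\eps)$. Put
\[
d=1-w(S),\quad m=w(H),\quad\alpha_0=\alpha(S^\star\setminus S),\quad\alpha_H=\alpha(H),\quad m_i=w(S)-w(S-i).
\]
By (T2) and Lemma~\ref{lem:basic}(i), $r\alpha_H\le\sum_{i\in H}m_i\le m$. So Lemma~\ref{lem:num} applies, and we take $\bar\alpha$, $x$ and $u$ from it.

\emph{Step 1: the small agents.}
Let $R=f(O\mid H)=1-d-m+\kappa c(O)$. Then $1/18\le1-r-\tau\le R\le1+O(\eps)$. By Lemma~\ref{lem:basic}(ii) and submodularity, $s(O)^2\le(1-\bar\alpha)R$. Lemma~\ref{lem:greedy} now gives $\mu$ and $G$ with
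\[
\hs(G)\le P\mu+O(\eps),\qquad f(G\mid H)\ge(1-u)(1-d-m)-O(\eps).
\]
Also $c(G)\le z\,\hs(G)=O(\eps)$.

\emph{Step 2: thresholds for the large agents.}
For $i\in H$ put $q_i=\sqrt{r\alpha_im_i}$. Then $q_i\ge r\alpha_i$, and $q(H)\le\sqrt{r\alpha_Hm}\le\tau$ by Cauchy--Schwarz. By submodularity, $c_i\le\alpha_if_S(i)=\alpha_i(m_i+\kappa c_i)$. Hence
\[
c_i(r-\kappa q_i)\le rc_i(1-\kappa\alpha_i)\le r\alpha_im_i=q_i^2,
\]
which rearranges to
\begin{equation}\label{eq:fund}
\frac{c_i}{q_i+\kappa c_i}\le\frac{q_i}r.
\end{equation}
Choose $H'\subseteq H$ maximizing $w(G\cup H')-q(H')$. Comparing with $H$ and using Lemma~\ref{lem:num}, we obtain
\begin{equation}\label{eq:surplus}
w(G\cup H')-q(H')\ \ge\ m+f(G\mid H)-q(H)-O(\eps)\ \ge\ \tau-O(\eps).
\end{equation}
Each $i\in H'$ has $f_{G\cup H'}(i)\ge q_i+\kappa c_i$. By submodularity, the same bound holds in $X\cup H'$ for every $X\subseteq G$. In particular, $w(H')\ge q(H')$.

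\emph{Step 3: making room.}
Let $\nu=q(H')/\tau\in[0,1]$. Let $X$ be the first set in the peeling sequence of $G$ over $H'$ with $\hs(X)\le(1-\nu)P\mu$, and let $T=X\cup H'$. By \eqref{eq:stable} and \eqref{eq:fund},
\[
p(T)\le\hs(X)/\mu+q(H')/r\le(1-\nu)P+\nu P=P.
\]
Let $\theta=\hs(X)/\hs(G)$, with $\theta=1$ if $X=G$. Each deletion removes size at most $2z$, so $\theta\ge1-\nu-O(\eps)$. By Lemma~\ref{lem:peel} and \eqref{eq:surplus},
\begin{align*}
w(T)&\ge w(H')+\theta f(G\mid H')-O(\eps)\\
&\ge(1-\theta)w(H')+\theta w(G\cup H')-O(\eps)\\
&\ge q(H')+\theta\tau-O(\eps)\ \ge\ \tau-O(\eps).\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sub}}

\begin{proof}[Proof of (i)]
Let $S^\star$ be optimal. By Lemma~\ref{lem:std} we may assume $p(S^\star)=w(S^\star)=1$. Take $y=\omega$, so that $P=1$ and $\tau=1-\omega$. The team $S^\star$ satisfies (T1), so it contains a trimmed team. Let $H$ be as in Lemma~\ref{lem:keysub}. If $w(H)>\tau$, then $H$ itself is listed and has payment at most $1$. Otherwise the lemma gives the required team.
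\end{proof}

\begin{proof}[Proof of (ii)]
Let $y$ attain the maximum in the definition of $\rho=\rsub(B)$, and put $\delta=BP$. The derivative of the maximized function is
\begin{equation}\label{eq:deriv}
e^{-y}-B\big((1+y)e^y-1\big).
\end{equation}
This expression decreases in $y$ and is positive at $0.295$ for every $B\le1$. So $y\ge0.295$, and \eqref{eq:deriv} is nonnegative at $y$. It follows that $\delta\le1/\big(e^y+(e^y-1)/y\big)\le0.4$.

Let $S^\star$ be optimal, with shares $a_1\ge a_2\ge\cdots$. We may assume that no singleton of $S^\star$ is a $\rho$-approximation, so $|S^\star|\ge2$. We will scale $f$ and $c$ together so that
\[
v:=(1-\delta)\tau=1/\rho\ \ge\ \varphi(S^\star)/\rho,
\]
and then find a listed budget-feasible team of profit at least $v-O(\eps)$. We use Lemma~\ref{lem:keysub} with $\kappa=0$ and with costs divided by $B$. Thus $\alpha_i=a_i/B$, and
\[
r\alpha_i=\frac{v\,a_i}{\delta(1-\delta)}.
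\]
First we find a team $S_0$ satisfying (T1).

\emph{Case A: $a_1+a_2\le1-\delta$.} Scale so that $f(S^\star)=1$, and take $S_0=S^\star$.

\emph{Case B: $a_1+a_2>1-\delta$.} Since $\varphi$ is BEST, $f(S^\star-1)>(1-1/\rho)\varphi(S^\star)$. Scale so that $f(S^\star-1)=1-v$, which gives $\varphi(S^\star)\le1$. If $g(\{2\})\ge v$ we are done. Otherwise $f(\{2\})<v/(1-a_2)$, and $S_0=S^\star\setminus\{1,2\}$ satisfies (T1) provided that
\[
1+\frac1{1-a_2}\le\frac{a_1+a_2}{\delta(1-\delta)}.
\]
If $a_2\le1/3$, the left side is at most $2.5\le1/\delta$. If $1/3\le a_2\le1/2$, it is at most $8a_2\le4(a_1+a_2)$, by convexity. So the inequality holds.

Now take a trimmed $S\subseteq S_0$, and let $H$ be as in Lemma~\ref{lem:keysub}. Every $X\subseteq H$ is listed. It has payment at most $a(X)\le B$, and by (T2) its reward is at least $v\,a(X)/(\delta(1-\delta))$. If some such $X$ has $a(X)\in[\delta,1-\delta]$, then $g(X)\ge v$ and we are done.

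Otherwise we claim that $a(H)<\delta$. In Case B this follows from $a(H)\le1-a_1-a_2$. In Case A, suppose that $a(H)\ge\delta$, and add the agents of $H$ in decreasing order of share until the total reaches $\delta$. If this takes at most two agents, the total is at most $1-\delta$. If it takes more, the last share is below $\delta/2$, and the total is below $3\delta/2\le1-\delta$. Either way we have a contradiction, which proves the claim.

If $f(H)>\tau$, then $g(H)\ge(1-\delta)\tau=v$. If $f(H)\le\tau$, then Lemma~\ref{lem:keysub} gives a listed team with payment at most $BP=\delta\le B$ and reward at least $\tau-O(\eps)$. Its profit is at least $v-O(\eps)$.
\end{proof}

\section{XOS Rewards}\label{sec:xos}

\paragraph{Algorithm 2.}
For all $z,\hat\lambda\in\Gamma$ and all $H\subseteq A$ with $|H|\le2/\eps$, do the following.
\begin{enumerate}[nosep]
\item Let $D$ be a demand set when each agent in $H\cup\{i:s_i\le z\}$ has price $\hat\lambda s_i$ and all other agents have prohibitive prices.
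\item Split $D\setminus H$ into blocks of size at most $2z$, all but the last of size at least $z$. The \emph{items} are the first $\lfloor1/\eps\rfloor+1$ blocks and the individual agents of $D\cap H$.
\item List the peeling sequence of every union of items.
\end{enumerate}

\subsection{Reward and Profit Regimes}

We analyze the algorithm in two regimes, one for reward and one for profit. Each has parameters $\beta$ and $\ell$, and a function $\pi_v$ for each target value $v>0$. We set $\pi_v(F)=0$ for $F\le v$, and for $F>v$ we define
\[
\begin{array}{llll}
\text{(R)}&\pi_v(F)=B,&\beta=B,&\ell=B;\\[2pt]
\text{(P)}&\pi_v(F)=\min\{B,1-v/F\},&\beta=\min\{B,\beta^*\},&\ell=\ln\frac1{1-\beta}.
\end{array}
\]
In both regimes put $t=\sqrt{2\ell}$, $\lambda=t/\beta$ and $\Lambda_v(F)=\int_0^F\pi_v$. Then $t^2\ge2\beta$ and $\lambda t<4$. The convex function $\Lambda_v$ lies above its tangent of slope $\beta$:
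\begin{equation}\label{eq:tangent}
\Lambda_v(F)\ge\beta F-\ell v.
\end{equation}
In regime (P), the tangent point is $F=v/(1-\beta)$, and $\lambda$ is the constant from the introduction. The function $2(1-\beta)\ell-\beta$ is concave in $\beta$ and vanishes at $0$ and $\beta^*$, so it is nonnegative in between. This gives $\lambda^2(1-\beta)\ge1$, and it shows that $\lambda$ is nonincreasing in $\beta$. Hence in regime (P),
\begin{equation}\label{eq:lam}
\lambda^2\ge1+\lambda t,\qquad\lambda^2\ge\frac1{\beta^*(1-\beta^*)}=4.9108\ldots,
\end{equation}
with equality in the second bound when $B\ge\beta^*$. Finally, $F=F_B(b)$ satisfies $\lambda^2b=F-2+1/F$. Therefore
\begin{equation}\label{eq:F}
1+\lambda^2b\le F_B(b)\le2+\lambda^2b,\qquad F_B(b)+1\le F_B(b+1/\lambda^2).
\end{equation}

\begin{lemma}[Key Lemma for XOS Rewards]\label{lem:keyxos}
Suppose that a team $S$ satisfies $s(S)\le2t$, $\;U:=f(S)-\lambda s(S)\ge1$, and
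\begin{equation}\label{eq:cond}
\frac t{t+s(S)}\big(2\beta U-c(S)\big)\ \ge\ \frac14\max_{i\in S}c_i.
\end{equation}
Then Algorithm~2 lists a team $T$ with $p(T)\le B$. In regime (R) it has $f(T)-c(T)/B\ge1-O(\eps)$, and in regime (P) it has $g(T)\ge1-O(\eps)$.
\end{lemma}

\begin{proof}
Take $z\in[\eps t,2\eps t]$, $\hat\lambda\in[\lambda,(1+\eps)\lambda]$ and $H=\{i\in S:s_i>z\}$. Then $|H|\le2/\eps$. Comparing $D$ with $S$ and with each $D-i$ gives
\[
f(D)\ge U-8\eps+\lambda s(D),\qquad f_D(i)\ge\lambda s_i\quad(i\in D).
\]
If $s(D\setminus H)\le t$, then every block is an item.

\emph{Case 1: $s(D)\le t$.}
Then $D$ is listed, and $p(D)\le s(D)/\lambda\le\beta\le B$. In regime (R) we have $c(D)/B\le s(D)t/B=\lambda s(D)$, as required. In regime (P), put $v=1-8\eps$ and $s=s(D)$. By \eqref{eq:lam},
\[
g(D)\ge(1-s/\lambda)(v+\lambda s)=v+(s/\lambda)(\lambda^2-v-\lambda s)\ge v.
\]

In the remaining cases, put $v=1-K\eps$ for a large absolute constant $K$, and let $\Psi$ be the potential of Lemma~\ref{lem:pot} for $\pi_v$. It suffices to find a union of items $X$ with $\Psi(X)>0$. Indeed, that lemma then gives a listed $T$ with $p(T)\le\pi_v(f(T))$ and $\Lambda_v(f(T))>c(T)$. In regime (R) this means $f(T)-c(T)/B>v$. In regime (P) it means $f(T)>v$ and $p(T)\le1-v/f(T)$, so $g(T)\ge v$.

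Take an additive $a\le f$ with $a(D)=f(D)$. Then $a_i\ge f_D(i)\ge\lambda s_i$ for $i\in D$. Define the additive function $\gamma(X)=\beta(a(X)-\lambda s(X))-c(X)/2$. From \eqref{eq:tangent}, $\ell=t^2/2$ and $\beta\lambda=t$, we get
\begin{equation}\label{eq:Psi}
\Psi(X)\ge\gamma(X)-\tfrac12(s(X)-t)^2+\tfrac12K\eps t^2.
\end{equation}

\emph{Case 2: $s(D\setminus H)\ge t$.}
Some union $X$ of blocks that are items has size in $[t,t+2z]$. It has $\gamma(X)\ge-c(X)/2\ge-zs(X)/2=-O(\eps t^2)$. So $\Psi(X)>0$ by \eqref{eq:Psi}.

\emph{Case 3: $s(D\setminus H)<t<s(D)$.}
Here $s(D)\le t+s(S)$ and $c(D)\le c(S)+zt$. Hence $\gamma(D)\ge\beta U-c(S)/2-O(\eps t^2)$. Sort the items by nonincreasing ratio of $\gamma$ to size, with items of size zero first. Let $X$ be a random choice between two consecutive prefixes, with probabilities such that $\mathbb E\,s(X)=t$. By the sorting and \eqref{eq:cond},
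\[
\mathbb E\,\gamma(X)\ge\frac t{s(D)}\gamma(D)\ge\frac18\max_{i\in S}c_i-O(\eps t^2).
\]
The two prefixes differ by one item, so $\mathbb E(s(X)-t)^2\le\frac14\max_{i\in S}c_i+z^2$. By \eqref{eq:Psi}, $\mathbb E\,\Psi(X)>0$.
\end{proof}

The next lemma verifies \eqref{eq:cond} in regime (P).

\begin{lemma}[From Reward to Profit]\label{lem:profit}
Let $S^\star$ be budget-feasible with shares $\alpha_i$, and let $S\subseteq S^\star$ satisfy $\alpha(S)\le b\le B$. Suppose that either
\begin{enumerate}[label=(\alph*),nosep]
\item $b\le4/5$ and $\alpha_i\le\beta^*$ for all $i\in S$, or
\item $\alpha_i\le1/\lambda^2$ for all $i\in S$.
\end{enumerate}
Then Algorithm~2 lists a budget-feasible $T$ with $g(T)\ge(1-O(\eps))f(S)/F_B(b)$.
\end{lemma}

\begin{proof}
Scale so that $f(S)=F_B(b)$. By Lemma~\ref{lem:basic}(ii), $s(S)^2\le bF_B(b)$, and so $f(S)-\lambda s(S)\ge1$. We may assume that $f(\{i\})<1+c_i$ for all $i\in S$, since otherwise a singleton will do. Let $S'\subseteq S$ maximize $f-\lambda s$. We apply Lemma~\ref{lem:keyxos} to $S'$, for which $U\ge1$.

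For $i\in S'$ put $\xi_i=c_i/(1+c_i)$, and let $\xi=\max_i\xi_i$. We have $\xi_i\le\alpha_i$ by Lemma~\ref{lem:basic}(iii). Also $\lambda s_i\le f_{S'}(i)<1+c_i$, which gives
\[
\xi(1-\xi)<1/\lambda^2\le\beta^*(1-\beta^*).
\]
Under either hypothesis $\xi\le\beta^*$, so $\xi<1-\beta^*<0.285$. Moreover $c(S')\le b/(1-\xi)$ and $\max_ic_i=\xi/(1-\xi)$. With $\theta=t/(t+s(S))$, condition \eqref{eq:cond} therefore follows from
\begin{equation}\label{eq:xi}
\theta\big(2\beta(1-\xi)-b\big)\ge\xi/4.
\end{equation}
In each case below $\theta>1/3$, which also gives $s(S')\le2t$.

Suppose that $B\le\beta^*$, so $b\le\beta$. Since $\lambda^2\beta\ge2$, \eqref{eq:F} gives $s(S)^2\le2\lambda^2\beta^2=2t^2$, so $\theta>0.414$. Also $\xi<1/(\lambda^2\beta^*)<0.7\beta$. The left side of \eqref{eq:xi} is at least $0.414\cdot0.43\beta>0.175\beta>\xi/4$.

Suppose that $B>\beta^*$, so $\beta=\beta^*$ and $t=1.5852\ldots$. Under (a), $s(S)^2\le0.8(2+0.8\lambda^2)<4.75$, so $\theta>0.42$. The left side of \eqref{eq:xi} then exceeds $0.42(2\beta^2-0.8)>0.09>\xi/4$. Under (b), $\xi<0.2037$ and $s(S)^2\le F_1(1)<6.763$, so $\theta>0.378$. The left side then exceeds $0.378\cdot0.139>0.052>\xi/4$.
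\end{proof}

\subsection{Proof of Theorem~\ref{thm:xos}}

Let $S^\star$ be optimal, with shares $\alpha_i$, and let $h$ be an agent of largest share.

\begin{proof}[Proof of (i)]
By Lemma~\ref{lem:std}, assume that $p(S^\star)=1$ and $w_\kappa(S^\star)=\rho=2+\sqrt3$. We use regime (R) with $B=1$, where $t=\lambda=\sqrt2$. Note that $\rho-\sqrt{2\rho}=1$. We may assume that $f(\{i\})<1+\kappa c_i$ for all $i\in S^\star$, and hence $c_i\le\alpha_i(1+\kappa c_i)$.

Let $S=\{i\in S^\star:\alpha_i\le1/2\}$. By Lemma~\ref{lem:basic}(iv), $s(S)\le\sqrt{2\rho}<2t$. It suffices to show that $U\ge\max\{1,c(S)\}$, since this implies \eqref{eq:cond}.

If $S=S^\star$, put $\gamma=\kappa c(S)$. Then $c(S)\le1+\gamma/2$, while Lemma~\ref{lem:basic}(ii) gives
\[
U\ge\rho+\gamma-\sqrt{2(\rho+\gamma)}\ge1+\gamma/2.
\]
Otherwise $S=S^\star-h$ and $\alpha(S)\le1/2$. Then $c(S)\le\sum_{i\in S}\alpha_i/(1-\alpha_i)\le1$. Also $f(S)\ge\rho+\kappa c_h-f(\{h\})>\rho-1$. So $U\ge f(S)-\sqrt{f(S)}>1.07$.
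\end{proof}

\begin{proof}[Proof of (ii)]
Let $b=p(S^\star)$ and $v=g(S^\star)/\rprof(B)$. If $S^\star$ satisfies (a) or (b) of Lemma~\ref{lem:profit}, we are done, since $f(S^\star)/F_B(b)\ge v$.

Otherwise $\alpha_h>1/\lambda^2$, and either $b>4/5$ or $\alpha_h>\beta^*$. In particular $B>\beta^*$, so $\rprof(B)=1+\lambda^2/4>2.22$. We may assume that $g(\{h\})<v$. Then $(1-b)f_{S^\star}(h)\le f_{S^\star}(h)-c_h<v$, and so $S=S^\star-h$ has $f(S)>1.22v/(1-b)$. The team $S$ satisfies (a) with $b'=b-\alpha_h<4/5$, because its shares are at most $1/2$. It remains to check that $f(S)\ge F_B(b')v$, for which we use \eqref{eq:F}. If $b>4/5$, then $f(S)>6.1v$ and $F_B(b')<6$. If $\alpha_h>\beta^*$, then $f(S)>4.2v$, $b'<0.285$ and $F_B(b')<3.5$.
\end{proof}

\begin{proof}[Proof of (iii)]
Let $v=\varphi(S^\star)/F_B(B)$. If $B\le\beta^*$ or $\alpha_h\le1/\lambda^2$, apply Lemma~\ref{lem:profit} to $S^\star$ with $b=B$. Otherwise we may assume that $\varphi(\{h\})<v$. Since $\varphi$ is BEST, \eqref{eq:F} gives
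\[
f(S^\star-h)>(F_B(B)-1)v\ge F_B(B-1/\lambda^2)\,v.
\]
The team $S^\star-h$ satisfies (a) with $b=B-1/\lambda^2<4/5$. In all cases Lemma~\ref{lem:profit} gives a listed budget-feasible $T$ with $\varphi(T)\ge g(T)\ge(1-O(\eps))v$.
\end{proof}

\section{Matching Lower Bounds}\label{sec:lb}

Both constructions have $n=k^2$ agents of equal cost and a uniformly random hidden set $T$ of $k$ agents. The reward function $f_T$ is compared with a symmetric function $f_0$. We fix small $\delta>0$, let $k\to\infty$, and then let $\delta\to0$. Constants in this section may depend on $B$ and $\delta$.

For constants $C,\eta>0$ and a fixed set $X$ with $|X|\le Ck$, a union bound over subsets of $X$ gives
\begin{equation}\label{eq:tail}
\Pr[\,|X\cap T|\ge\eta k\,]\le\big(eC/(\eta k)\big)^{\eta k}=2^{-\Omega(k)}.
\end{equation}
We will show that any fixed query has the same answer for $f_T$ and $f_0$, except with probability $2^{-\Omega(k)}$. We may assume that the algorithm queries all singletons, its output $X$, and every $X-i$. Fix its random bits, and take a union bound over the queries it makes on $f_0$. With probability $1-o(1)$, it returns on $f_T$ a team with the same reward and payment as under $f_0$. So it suffices to compare the optimum under $f_T$ with the optimum under $f_0$.

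The hard BEST objectives come from the following observation.

\begin{lemma}[Switching Objectives]\label{lem:switch}
An objective that equals the welfare on teams passing a polynomial-time test, and equals the profit on all other teams, is BEST for XOS rewards.
\end{lemma}

\begin{proof}
We have $g\le w_1\le f$, and $g=w_1$ on singletons. So $g\le\varphi\le f$, and subadditivity gives $\varphi(S)\le w_1(S)\le f(S-i)+\varphi(\{i\})$.
\end{proof}

\subsection{Submodular Rewards}

\begin{proof}[Proof of Theorem~\ref{thm:lb}(i)]
Fix $b\in(0,B]$, and give every agent cost $(1-\delta)b/k^2$. Put $\eta=1-1/k$ and $j_0=\lfloor\delta k\rfloor$. Define $\chi(j)=\eta^j$ for $j\le j_0$, and $\chi(j)=\eta^{j_0}(1-(j-j_0)/k)$ for $j_0\le j\le k$. Let
\[
f_T(X)=\min\{1-\delta,\ 1-\chi(|X\cap T|)\,\eta^{|X\setminus T|}\},\qquad f_0(X)=\min\{1-\delta,\ 1-\eta^{|X|}\}.
\]
The function $\chi$ is nonnegative, decreasing and convex. So all marginals of $1-\chi(|X\cap T|)\eta^{|X\setminus T|}$ are nonnegative and nonincreasing. Truncation preserves this, and $f_T$ is monotone submodular.

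If $|X\cap T|\le j_0$, then $f_T(X)=f_0(X)$. If $|X|\ge k\ln(1/\delta)$, then both equal $1-\delta$, because $\chi(j)\le\eta^j$. By \eqref{eq:tail}, a value query distinguishes the two functions with probability $2^{-\Omega(k)}$.

Let $S^\star\subseteq T$ have $\lfloor(1-\delta)k\rfloor$ agents. For large $k$ we have $\delta\le\chi(|S^\star|)\le3\delta$, and all marginals in $S^\star$ equal $\eta^{j_0}/k\ge(1-\delta)/k$. Hence
\[
p(S^\star)\le b,\qquad f_T(S^\star)\ge1-3\delta,\qquad c(S^\star)\le1/k.
\]
Under $f_0$, a team $X$ of $j$ agents has marginals at most $\eta^{j-1}/k$. Writing $\eta^j=e^{-y}$, we get for large $k$
\[
f_0(X)\le1-e^{-y},\qquad p(X)\ge(1-2\delta)\,b\,ye^y.
\]
Now let $\delta\to0$.

For reward and welfare, take $b=B$. Feasibility forces $y\le\omega$ in the limit, so the ratio tends to at least $1/(1-\omega)$.

For profit, take $b=\min\{B,\omega^2\}$. By \eqref{eq:deriv}, the function $(1-bye^y)(1-e^{-y})$ is concave, and its derivative at $\omega$ is $\omega-b/\omega\ge0$. If $b=\omega^2$, its maximum is at $\omega$. If $b=B$, feasibility forces $y\le\omega$. In both cases the profit under $f_0$ is at most $(1-b)(1-\omega)$ in the limit, while $S^\star$ earns at least $1-b$.

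For the BEST objective, take $b=B$ and use Lemma~\ref{lem:switch} with the test $f(S)\ge1/2$. The team $S^\star$ passes, and its value tends to $1$. Every feasible team under $f_0$ fails, since $1-\omega<1/2$. Its value is therefore its profit, which is at most $1/\rsub(B)$ in the limit.
\end{proof}

\subsection{XOS Rewards}

We use either regime of Section~\ref{sec:xos} with $v=1$, and write $\pi=\pi_1$ and $\Lambda=\Lambda_1$. Define $\Theta(x)\ge1$ by
\[
\Lambda(\Theta(x))=x^2/2\quad(0\le x\le t),\qquad\Theta(x)=\lambda x\quad(x\ge t).
\]

\begin{lemma}[The Hard Curve]\label{lem:curve}
The function $\Theta$ is well defined, continuous and increasing. The ratio $\Theta(x)/x$ is nonincreasing, and $\Theta(x)<1+\lambda x$ for $x>0$.
\end{lemma}

\begin{proof}
In regime (R), $\Theta(x)=1+x^2/(2B)$ on $[0,t]$, and all claims are immediate.

In regime (P), $\lambda t=2\ell/\beta\ge1/(1-\beta)$, with equality if $\beta=\beta^*$. So $\Lambda(F)=F-1-\ln F$ on $[1,1/(1-\beta)]$, and $\Lambda(F)=\beta F-\ell$ on $[1/(1-\beta),\lambda t]$. In particular $\Lambda(\lambda t)=t^2/2$, so the two definitions agree at $t$.

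The ratio $\Theta(x)/x$ is nonincreasing if $F\pi(F)-2\Lambda(F)\ge0$ on $[1,\lambda t]$. On the first interval this expression is $2\ln F-(F-1)$, which is concave and vanishes at $1$ and $1/(1-\beta^*)$. On the second it is $2\ell-\beta F\ge0$.

Finally, for $0<x<t$, \eqref{eq:lam} gives $\pi(1+\lambda x)=\min\{B,\lambda x/(1+\lambda x)\}>x/\lambda$. Integrating, we get $\Lambda(1+\lambda x)>x^2/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}(ii)]
Fix $b\in(0,B]$, and let $\sigma>0$ solve $\sigma^2=b(1-\delta+\lambda\sigma)$. By Lemma~\ref{lem:curve} and continuity, $\Theta(\sigma)<1-\delta+\lambda\sigma$ for small $\delta$. For a large integer $M$, give every agent size $s=t/M$. Put $k=\lfloor\sigma/s\rfloor-1$ and $\mu=\lambda s+(1-\delta)/k$. Define $f_0(\emptyset)=0$ and
\[
f_0(X)=\Theta(s|X|)\quad(X\ne\emptyset),\qquad f_T(X)=\max\{f_0(X),\ \mu|X\cap T|\}.
\]
By Lemma~\ref{lem:curve}, $f_0$ is the maximum over nonempty $Y$ of the additive functions $X\mapsto|X\cap Y|f_0(Y)/|Y|$. So $f_0$ and $f_T$ are XOS. Nonempty teams satisfy $f_0(X)\ge\max\{1,\lambda s|X|\}$. Dividing rewards and costs by a common factor puts the rewards in $[0,1]$, so we ignore that constraint.

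\emph{The hidden team.}
For large $M$ we have $(k-1)\mu>\Theta(ks)$. So $f_T(T)=k\mu$, and all marginals in $T$ equal $\mu$. Hence $p(T)=(ks)^2/(1-\delta+\lambda ks)<b$ and $c(T)=o(1)$. As $M\to\infty$ and then $\delta\to0$, the reward of $T$ tends to the solution of $F=1+\lambda\sqrt{bF}$.

\emph{Value queries.}
If $f_T(X)\ne f_0(X)$, then $|X\cap T|>1/\mu=\Omega(k)$ and $|X|<k\mu/(\lambda s)=O(k)$. By \eqref{eq:tail}, this has probability $2^{-\Omega(k)}$.

\emph{Demand queries.}
Fix prices $q$, and let $Q=\{i:q_i<\lambda s-\delta/(3k)\}$. We show that, except with probability $2^{-\Omega(k)}$, no $X$ with $f_T(X)>f_0(X)$ is in demand under $f_T$. Since $f_T\ge f_0$, the two functions then have the same demand sets.

The utility of such an $X$ is at most $\sum_{i\in T}\max\{\mu-q_i,0\}\le k\mu$. If $|Q|>3k^2\mu/\delta$, then $Q$ has utility greater than $k\mu$. Otherwise $|Q|=O(k)$, and by \eqref{eq:tail} we may assume that $|Q\cap T|\le\delta/(3\mu)$. The utility of $X$ is then at most
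\[
\delta/3+k\big(\mu-\lambda s+\delta/(3k)\big)=1-\delta/3.
\]
If $X$ is in demand, its utility is nonnegative, so it contains an agent of price at most $\mu$. That agent alone has utility at least $1-\mu>1-\delta/3$, which is a contradiction.

\emph{Teams under $f_0$.}
A singleton has reward $1+o(1)$. Let $X$ have $j\ge2$ agents, and put $x=js$. If $j\le M$, let $\Delta=\Theta(x)-\Theta(x-s)$ be the common marginal. By convexity of $\Lambda$,
\[
\pi(\Theta(x-s))\,\Delta\le\tfrac12\big(x^2-(x-s)^2\big)<xs,\qquad\text{so}\qquad p(X)=xs/\Delta>\pi(\Theta(x-s)).
\]
In regime (R), $X$ is infeasible. In regime (P), either $X$ is infeasible or $g(X)<\Theta(x)/\Theta(x-s)$, which is $1+o(1)$ by uniform continuity.

If $j>M$, then $p(X)=x/\lambda>\beta$, so $X$ is infeasible unless $\beta=\beta^*<B$. In that case $t>\lambda/2$, and $g(X)=x(\lambda-x)\le t(\lambda-t)=1$. In all cases, a feasible team has reward at most $\lambda^2B$.

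\emph{Conclusion.}
For reward and welfare, use regime (R) with $b=B$. No team of two or more agents is feasible under $f_0$, while the reward and welfare of $T$ tend to the solution $2+\sqrt3$ of $F=1+\sqrt{2F}$.

For profit, use regime (P) with $b$ maximizing $(1-b)F_B(b)$. Feasible teams under $f_0$ have profit at most $1+o(1)$, while the profit of $T$ is at least $\rprof(B)$ in the limit.

For the BEST objective, use regime (P) with $b=B$. Fix a rational $K\in(\lambda^2B,\lambda^2B+1)$, and use Lemma~\ref{lem:switch} with the test $f(S)\ge K\max_if(\{i\})$. By \eqref{eq:F}, $T$ passes, and its value tends to $\rxos(B)$. Every feasible team under $f_0$ fails, and so has value at most $1+o(1)$.
\end{proof}

In both constructions the bounds on payments and utilities tolerate exponentially small errors. The instances can therefore be rounded to polynomially many bits. In the XOS case, we round the numbers $f_0(X)/|X|$ up to a common grid, which keeps them nonincreasing in $|X|$.

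\end{document}
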